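\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qt}[thm]{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\rH}{\mathrm H}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
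\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}

\title[Non-archimedean K\"ahler groups]{Non-archimedean K\"ahler groups need not be virtually projective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct a smooth proper rigid-analytic variety over a finite extension of $\QQ_p$, with smooth projective reduction, such that no open subgroup of its geometric fundamental group is the profinite completion of a K\"ahler group.

The $p$-adic counterpart of the question whether K\"ahler groups are projective therefore has a negative answer, even up to finite index.
\end{abstract}

\maketitle

\section*{Introduction}

Since the work of Li \cite{Li20} and Hansen--Li \cite{HL20}, smooth proper rigid varieties with projective reduction\footnote{That is, admitting a formal model whose special fibre is projective.} have been regarded as the $p$-adic counterparts of compact K\"ahler manifolds. The analogy raises the following question.

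\begin{qt}\label{question}
Is the fundamental group\footnote{For a rigid variety over a $p$-adic field, or a variety over a finite field, $\pi_1$ denotes the \emph{geometric} fundamental group unless we say otherwise. It is the profinite group classifying finite \'etale covers over $\CC_p$, resp.\ over $\overline{\mathbb F}_p$. A \emph{K\"ahler group} is the topological fundamental group of a compact K\"ahler manifold.} of a smooth proper rigid variety with projective reduction always the \'etale fundamental group of a smooth complex projective variety? Is this true at least after passing to a finite \'etale cover?
\end{qt}

Both parts have a negative answer, already when the reduction is smooth.

\begin{thm}\label{main}
For every prime $p$ there are a finite extension $K$ of $\QQ_p$ and a smooth proper formal scheme $\fX$ of relative dimension $8$ over $\cO_K$, with projective and geometrically connected special fibre $X_0$, whose generic fibre $X$ has the following properties.
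\begin{enumerate}[(i)]
\item No open subgroup of $\pi_1(X)$ is isomorphic to the profinite completion of a K\"ahler group.
\item For every prime $\ell$, including $\ell=p$, there is an open subgroup $\Pi_\ell\subset\pi_1(X)$ such that no open subgroup of $\Pi_\ell$ has the same pro-$\ell$ completion as a K\"ahler group.
\end{enumerate}
Assertion (i), and assertion (ii) for $\ell\neq p$, also hold for $\pi_1(X_0)$.
\end{thm}

Over $\CC$ the question goes back to Johnson and Rees \cite{JR87}. It has just received a positive answer in a preprint of Jiang and Li \cite{JL26}, to which we refer for the earlier partial results. The last step of their proof deforms a family of complex tori into an abelian scheme with the same monodromy. Our example is a family of abeloid varieties over a curve, and it shows that this step has no $p$-adic version.

Two earlier constructions are close to ours. Petrov \cite{Pet21} used non-algebraizable formal abelian schemes to show that projective reduction does not imply Hodge symmetry. His varieties are finite \'etale quotients of the product of an abeloid variety and a projective variety, so they have finite covers whose fundamental groups occur over $\CC$. In characteristic $p$, Esnault, Srinivas and Stix \cite{ESS} found projective varieties whose fundamental group prevents them from lifting to characteristic $0$. Their obstruction is the Schur index of a representation of a finite group. It too disappears on a finite cover, whose fundamental group is that of a curve. The obstruction used here survives on all finite covers, and it is compatible with the existence of a formal lifting (Corollary \ref{lifting}).

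\medskip

The proof of Theorem \ref{main} plays two families over the same curve against each other. Let $V_1,V_2,V_3$ be local systems of rank $2$ on a complex curve, with Zariski dense monodromy in $\SL_2^3$. If $V_1\otimes V_2\otimes V_3$ occurs in the first cohomology of the fibres of a K\"ahler fibration, then two of the $V_i$ must be unitary. These two are quaternionic, so their multiplicities in that cohomology are even. Hence the first cohomology cannot be
\begin{equation}\label{forbidden}
V_1\oplus V_2\oplus V_3\oplus (V_1\otimes V_2\otimes V_3).
\end{equation}
We first show that this restriction can be read from the pro-$\ell$ completion of the fundamental group (Theorem \ref{criterion}).

We then realize \eqref{forbidden} over a Shimura curve. The last summand comes from Mumford's family of abelian fourfolds \cite{Mum69}. The curve also carries a family of abelian sixfolds in which each $V_i$ occurs twice. For a suitable choice of its complex structure, this family becomes isogenous to a square modulo $p$ (Proposition \ref{square}). One factor of the square lifts formally, because its $p$-divisible group does (Proposition \ref{half}).

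\section{A restriction on pro-$\ell$ completions of K\"ahler groups}

Fix a prime $\ell$. A \emph{pro-$\ell$ surface group} of genus $g$ is the pro-$\ell$ completion of the fundamental group of a compact Riemann surface of genus $g$. Cohomology of profinite groups is continuous cohomology.

\begin{thm}\label{criterion}
Let $1\to T\to P\to Q\to 1$ be an exact sequence of pro-$\ell$ groups, where $Q$ is a pro-$\ell$ surface group of genus $g\geq 2$ and $T$ is a finitely generated $\ZZ_\ell$-module. Assume that the representation of $Q$ on $T\otimes\Qlb$ has the form \eqref{forbidden}, where the $V_i$ have dimension $2$ and the image of $Q$ is a Zariski dense subgroup of $\SL(V_1)\times\SL(V_2)\times\SL(V_3)$. Then $P$ is not the pro-$\ell$ completion of a K\"ahler group.
\end{thm}

The proof combines three known ideas. A fibration onto a curve can be recovered from a pro-$\ell$ completion; see \cite{vDdB21} for a much more general statement. In a tensor product of weight one only one factor has a non-trivial Hodge decomposition, as in Mumford's construction. Finally, quaternions do not act on a real plane, which is the point of Serre's remark on supersingular elliptic curves and of \cite{ESS}.

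We use Deligne's semisimplicity theorem in the following form \cite[1.12--1.13]{Del87}. The local system underlying a polarizable complex variation of Hodge structure on a smooth quasi-projective curve is a direct sum $\bigoplus W_a\otimes N_a$, with the $W_a$ irreducible and pairwise non-isomorphic. Each $W_a$ underlies a polarizable complex variation, unique up to a shift of the indices. The vector spaces $N_a$ have Hodge decompositions for which the direct sum is a decomposition of variations.

In particular, for an irreducible local system $W$ underlying a polarizable variation $\bigoplus W^r$, the number
$$\lambda(W)=\max\{r : W^r\neq 0\}-\min\{r : W^r\neq0\}$$
depends only on the local system.

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $P$ is the pro-$\ell$ completion of $\Gamma=\pi_1(Y)$, with $Y$ compact K\"ahler.

Let $W$ be a continuous representation of $P$ over a finite extension of $\QQ_\ell$. Since $\Gamma$ is finitely generated, a $1$-cocycle $\Gamma\to W$ takes its values in a $P$-stable lattice $W_0$. It defines a homomorphism from $\Gamma$ to the pro-$\ell$ group $W_0\rtimes P$, so it extends uniquely to a continuous cocycle on $P$. Therefore
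\begin{equation}\label{comparison}
\rH^1(P,W)=\rH^1(\Gamma,W)=\rH^1(Y,W).
\end{equation}
If $W$ is a representation of $Q$, we also have the exact sequence
\begin{equation}\label{fiveterm}
0\to \rH^1(Q,W)\to \rH^1(P,W)\to \Hom_Q(T,W)\to \rH^2(Q,W).
\end{equation}
By Poincar\'e duality for $Q$ \cite[I.4.5]{Ser94}, the last term is dual to $(W^\vee)^Q$.

\smallskip
\emph{Step 1: the quotient $Q$ comes from a fibration.} Take $W=\QQ_\ell$. The representation \eqref{forbidden} has no trivial quotient, so $\rH^1(Y,\QQ_\ell)=\rH^1(Q,\QQ_\ell)$. This space has dimension $2g$, and the cup product on it factors through the line $\rH^2(Q,\QQ_\ell)$. The image of $\bigwedge^2\rH^1(Y,\QQ)$ in $\rH^2(Y,\QQ)$ is thus a Hodge substructure of dimension at most $1$, and so it has no part of type $(2,0)$. Hence the wedge product of any two holomorphic $1$-forms on $Y$ vanishes, and the Albanese image of $Y$ is a curve $\Sigma$. In this situation $\Sigma$ is smooth of genus $g$ and the Albanese map $f:Y\to\Sigma$ has connected fibres \cite[\S 9]{Uen75}.

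The map $f$ induces a surjection from $P$ onto the pro-$\ell$ completion $Q'$ of $\pi_1(\Sigma)$. By Lemma \ref{normal} below, the image of $T$ in $Q'$ is trivial. We obtain a surjection $Q\to Q'$ between isomorphic finitely generated profinite groups, which is necessarily an isomorphism. From now on we identify $Q$ with $Q'$.

\smallskip
\emph{Step 2: multiplicities.} Choose a field isomorphism $\Qlb\simeq\CC$. The $V_i$ become complex local systems on $\Sigma$. Their joint monodromy is Zariski dense in $\SL_2(\CC)^3$, because $\pi_1(\Sigma)$ is dense in $Q$. The four local systems
$$V_1,\quad V_2,\quad V_3,\quad V_1\otimes V_2\otimes V_3$$
are therefore irreducible, non-trivial, self-dual and pairwise non-isomorphic. Let $W$ be one of them. Then $\Hom_Q(T,W)$ is a line and $\rH^2(Q,W)=0$. Combining \eqref{fiveterm} with \eqref{comparison}, applied both to $Y$ and to $\Sigma$, we get
\begin{equation}\label{jump}
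\dim \rH^1(Y,f^*W)=\dim \rH^1(\Sigma,W)+1.
\end{equation}

\smallskip
\emph{Step 3: Hodge theory.} Let $\Sigma^\circ\subset\Sigma$ be the set of regular values of $f$. The four local systems remain irreducible on $\Sigma^\circ$. By \eqref{jump} and Lemma \ref{fibre} below, some class in $\rH^1(Y,f^*W)$ is non-zero on a smooth fibre. It gives a non-zero section of $R^1f_*\CC\otimes W$ over $\Sigma^\circ$, hence an embedding of $W\simeq W^\vee$ into $R^1f_*\CC$ over $\Sigma^\circ$. The latter is a variation of types $(1,0)$ and $(0,1)$, polarized by a K\"ahler class of $Y$. By Deligne's theorem, $W$ underlies a polarizable variation on $\Sigma^\circ$, and $\lambda(W)\leq 1$.

The tensor product of the variations on the $V_i$ is a polarizable variation on $V_1\otimes V_2\otimes V_3$. By uniqueness,
$$\lambda(V_1)+\lambda(V_2)+\lambda(V_3)=\lambda(V_1\otimes V_2\otimes V_3)\leq 1 .$$
Thus $\lambda(V_i)=0$ for some $i$. The polarization of this $V_i$ is a flat definite Hermitian form, so its monodromy lies in $\mathrm{SU}(2)$. Consequently $V_i$ has a flat antilinear endomorphism of square $-1$. This makes $\rH^1(Y,f^*V_i)$ and $\rH^1(\Sigma,V_i)$ vector spaces over the quaternions. Both have even complex dimension, which contradicts \eqref{jump}.
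\end{proof}

Two standard facts were left aside in the argument.

\begin{lem}\label{normal}
Let $Q$ be a pro-$\ell$ surface group of genus $g\geq2$. A closed normal subgroup $N\subset Q$ which is a finitely generated $\ZZ_\ell$-module is trivial.
\end{lem}

\begin{proof}
Let $x\in N$ be non-trivial, and let $U$ be an open normal subgroup of $Q$ not containing $x$. Put $\Phi=Q/U$. The space $U^{\mathrm{ab}}\otimes\QQ_\ell$ is the first homology of an unramified $\Phi$-cover of a surface of genus $g$. By the Lefschetz formula it is isomorphic to $\QQ_\ell^2\oplus\QQ_\ell[\Phi]^{2g-2}$, so $x-1$ has rank at least $(g-1)|\Phi|$ on it. On the other hand $[x,U]\subset N\cap U$, so this rank is at most the rank of $N$. This is absurd, since $|\Phi|$ can be taken arbitrarily large.
\end{proof}

\begin{lem}\label{fibre}
Let $f:Y\to\Sigma$ be a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a smooth curve, and let $W$ be a complex local system on $\Sigma$. A class in $\rH^1(Y,f^*W)$ which vanishes on a smooth fibre comes from $\rH^1(\Sigma,W)$.
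\end{lem}

\begin{proof}
Let $N$ be the kernel of the surjection $\pi_1(Y)\to\pi_1(\Sigma)$, and let $N_0\subset N$ be the image of the fundamental group of the fibre. The quotient $\pi_1(Y)/N_0$ is the orbifold fundamental group of $\Sigma$ defined by the multiple fibres \cite[\S 4]{Cat03}. Hence $N/N_0$ is generated by elements of finite order. A cocycle representing the class restricts to a homomorphism from $N$ to a complex vector space. It vanishes on $N_0$ by assumption, hence on $N$, and so it descends to $\pi_1(\Sigma)$.
\end{proof}

\section{Application to formal abelian schemes}

The prime $p$ is now fixed. We choose:
\begin{itemize}
\item a totally real cubic field $F$ in which $p$ is inert,\footnote{Such a field exists by weak approximation, applied to the coefficients of a monic cubic polynomial.} with real places $\tau_1,\tau_2,\tau_3$ and completion $F_p=F\otimes\QQ_p$;
\item the quaternion algebra $D$ over $F$ which is ramified exactly at $\tau_2$ and $\tau_3$;
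\item an integer $\delta>0$ such that $-\delta$ is a square in $\ZZ_p^\times$, and the CM field $E=F(\iota)$, where $\iota^2=-\delta$.
\end{itemize}
Thus $E\otimes\QQ_p=F_p\times F_p$. The field $E$ splits $D$, so we may fix an embedding $E\subset D$ and a maximal order $\cO_D$ containing $\cO_E$.

Let $S$ be the algebraic group over $\QQ$ of elements of $D$ of reduced norm $1$. Over an algebraically closed field of characteristic $0$ it becomes $\SL_2^3$. We write $V_1,V_2,V_3$ for the standard representations of the three factors.

\subsection{Two abelian schemes over a Shimura curve}

The group $S$ has two rational representations of interest. The first is $H=D$, on which $S$ acts by left multiplication. Its commutant is $D$ acting on the right, and in particular $H$ is an $E$-vector space of dimension $2$. The second is due to Mumford \cite[\S 4]{Mum69}. All local invariants of the corestriction of $D$ to $\QQ$ vanish, so this corestriction is $\mathrm M_8(\QQ)$, and the norm map makes $S$ act on $H'=\QQ^8$. After extension of scalars,
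$$H\simeq (V_1\oplus V_2\oplus V_3)^{\oplus 2},\qquad H'\simeq V_1\otimes V_2\otimes V_3 .$$

\begin{prop}\label{shimura}
There are a finite extension $K$ of $\QQ_p$, an isomorphism $\overline K\simeq\CC$, a smooth projective curve $\cC$ over $\cO_K$ with geometrically connected fibres of genus at least $2$, and polarized abelian schemes $\cA$ and $\cM$ over $\cC$, of relative dimensions $6$ and $4$, with the following properties.
\begin{enumerate}[(a)]
\item The fundamental group of $\cC(\CC)$ is a Zariski dense subgroup $\Delta\subset S(\QQ)$. Its representations on the first rational homology of the fibres of $\cA$ and $\cM$ are $H$ and $H'$.
\item The ring $\cO_E$ acts on $\cA$, inducing right multiplication on $H$. The Rosati involution induces complex conjugation on $E$.
\item On the Lie algebra of $\cA_K$, each of the two eigenvalues $\pm\sqrt{-\delta}$ of $\iota$ has multiplicity $3$.
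\end{enumerate}
\end{prop}

The construction of $\cA$ is of a classical kind (see \cite[\S 6]{Del71}). At the places $\tau_2$ and $\tau_3$ the monodromy is unitary, and the complex structure must be chosen in its commutant. We make opposite choices at these two places in order to obtain (c).

Good reduction comes from the following results. A Shimura variety of Hodge type, whose level is hyperspecial at $p$ and sufficiently small away from $p$, has a smooth integral canonical model at each place above $p$ of its reflex field (\cite{Kis10}, and \cite{KM16} for $p=2$). By the extension property of these models, a morphism of Shimura data to a Siegel datum which is compatible with the hyperspecial levels induces a morphism of integral models. Finally, the model is projective if the adjoint group is anisotropic over $\QQ$ \cite[\S 4.1]{Mad19}.

\begin{proof}[Proof of Proposition \ref{shimura}]
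Let $Z$ be the $\QQ$-torus of elements of $E$ of norm $1$ over $F$. It acts on $H$ by right multiplication, and we let it act trivially on $H'$. Let $G$ be the image of $\mathbb G_m\times S\times Z$ in $\GL(H\oplus H')$, where $\mathbb G_m$ acts by homotheties. Its derived group is $S$, and its adjoint group is $\QQ$-simple and anisotropic.

Put $j=\iota/\sqrt\delta\in E\otimes\RR$, and decompose $S(\RR)$ and $Z(\RR)$ according to the three real places of $F$. Define $h:\CC^\times\to G(\RR)$ by
$$h(re^{i\theta})=\bigl(r,\ (e^{\theta j},1,1),\ (1,e^{\theta j},e^{-\theta j})\bigr).$$
This is a complex structure on both $H_\RR$ and $H'_\RR$. On $H_\RR=\prod_i D\otimes_{F,\tau_i}\RR$, the operator $I=h(i)$ is
$$I(x_1,x_2,x_3)=(jx_1,\ x_2j,\ -x_3j).$$
Right multiplication by $j$ coincides with $I$ on complex subspaces of dimensions $1$, $2$, $0$ of the three factors, and with $-I$ on subspaces of dimensions $1$, $0$, $2$. This will give (c).

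Choose $c\in F$ which is a unit at $p$ and has signs $(+,+,-)$, and set
$$\psi(x,y)=\mathrm{Tr}_{F/\QQ}\trd(c\,x\iota\bar y)\qquad (x,y\in H).$$
This form is alternating and invariant under $S\times Z$, and $\psi(xe,y)=\psi(x,y\bar e)$ for $e\in E$. Write $x_1=x_1^++x_1^-$, where $x_1^+$ commutes and $x_1^-$ anticommutes with $j$. Then
$$\frac{\psi(x,Ix)}{2\sqrt\delta}=\tau_1(c)\bigl(\nrd x_1^+-\nrd x_1^-\bigr)+\tau_2(c)\nrd x_2-\tau_3(c)\nrd x_3 ,$$
which is positive definite.

The space $H'$ carries an $S$-invariant alternating form $\psi'$, unique up to a scalar. Over $\RR$ it is a multiple of the tensor product of the determinant on $\RR^2$ with the norm form on Hamilton's quaternions, and $I$ acts on the factor $\RR^2$. So $\psi'$ is a polarization for one choice of sign. Hence $G$ and the conjugacy class of $h$ form a Shimura datum of Hodge type, whose connected domain is the upper half-plane.

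We turn to the level at $p$. The form $\psi$ is perfect on $\cO_D\otimes\ZZ_p\simeq\mathrm M_2(\cO_{F_p})$, since $F_p$ is unramified and $c\iota$ is a unit. The representation $H'\otimes\QQ_p$ of $S_{\QQ_p}$ is the tensor induction of $F_p^2$ from $F_p$ to $\QQ_p$. After rescaling, $\psi'$ is perfect on the lattice obtained by tensor induction from $\cO_{F_p}^2$. The Weil restrictions of $\SL_2$ and $\mathbb G_m$ from $\cO_{F_p}$ to $\ZZ_p$ are reductive models of $S_{\QQ_p}$ and $Z_{\QQ_p}$, and they act on these two lattices. Divide their product with $\mathbb G_m$ by the closure of the finite central kernel of the map to $G_{\QQ_p}$. We get a reductive model of $G_{\QQ_p}$, hence a hyperspecial subgroup of $G(\QQ_p)$, which preserves both lattices.

Now take a neat and sufficiently small level away from $p$, preserving $\cO_D$ and a lattice of $H'$ with the above completion at $p$. The results recalled before the proof give a smooth projective model of the Shimura curve, with polarized abelian schemes $\cA$ and $\cM$ attached to $(H,\psi)$ and $(H',\psi')$. After a finite extension of scalars, we take for $\cC$ the neutral component.

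The curve $\cC(\CC)$ is the quotient of the upper half-plane by a neat arithmetic subgroup $\Delta$ of $G(\QQ)$. Arithmetic subgroups of the torus $G/S$ are finite, because $Z(\RR)$ is compact. Therefore $\Delta\subset S(\QQ)$, and $\Delta$ is Zariski dense in $S$ by Borel's density theorem. Right multiplication by $\cO_E$ commutes with $G$, so it acts on $\cA_\CC$. This action is defined over a finite extension of $K$, and it then extends to $\cA$ because $\cC$ is normal \cite[I.2.7]{FC90}.
\end{proof}

\subsection{Reduction modulo $p$ and formal lifting}

Let $k$ be the residue field of $K$. A subscript $0$ denotes the special fibre over $k$. We allow ourselves to replace $K$ by a finite unramified extension.

The decomposition $\cO_E\otimes\ZZ_p=\cO_{F_p}\times\cO_{F_p}$ splits the $p$-divisible group of $\cA$:
$$\cA[p^\infty]=\cG\times\cG' .$$
By Proposition \ref{shimura}(c), both factors have dimension $3$. Let $\varepsilon\in\cO_E\otimes\ZZ_p$ be the idempotent which cuts out $\cG$. Modulo $p$, the abelian scheme itself splits up to isogeny.

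\begin{prop}\label{square}
After a finite extension of $k$, the algebra $\End(A_0)\otimes\QQ$ of the abelian scheme $A_0\to C_0$ is isomorphic to $\mathrm M_2(F)$.
\end{prop}

This is an instance of the relations between Shimura varieties modulo $p$ found by Helm \cite{Hel12} and Tian--Xiao \cite{TX16}, who describe strata of Hilbert modular varieties in terms of quaternionic Shimura varieties. We give a direct proof of the statement needed here.

\begin{proof}
We may assume that $C_0$ has a $k$-point $x$ and that $q=|k|$ is a square. Let $\ell\neq p$. Lifting $x$ to $\cC$, we identify the rational Tate module $V_\ell(A_x)$ with $H\otimes\QQ_\ell$, compatibly with the action of $E$ and, up to a scalar, with $\psi$. The specialization map $\pi_1(\cC_{\overline K})\to\pi_1(C_0)$ is surjective. Hence the geometric monodromy group of $A_0$ is the closure of $\Delta$ in $S(\QQ_\ell)$.

The arithmetic monodromy group is topologically generated by this group and by the Frobenius endomorphism $\varphi$ of $A_x$. The endomorphism $\varphi$ is $E$-linear and multiplies $\psi$ by $q$. By Lemma \ref{determinant} below, after a finite extension of $k$ which does not depend on $\ell$, its determinant over $E\otimes\QQ_\ell$ equals $q$.

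The group of $E$-linear automorphisms of $H$ which preserve $\psi$ and have determinant $1$ over $E$ is a form of $\SL_2^3$ containing $S$. It is therefore equal to $S$, and so $\varphi/\sqrt q\in S(\QQ_\ell)$. Thus the arithmetic monodromy group has the same commutant as $S$.

We have $\End(A_0)=\End(A_{0,k(C_0)})$. The Tate conjecture for endomorphisms of abelian varieties over $k(C_0)$, proved by Zarhin and Mori (see \cite[Chap.~XII]{MB85}), now gives
$$\End(A_0)\otimes\QQ_\ell= D^{\mathrm{op}}\otimes\QQ_\ell\simeq \mathrm M_2(F\otimes\QQ_\ell)\qquad\text{for all }\ell\neq p .$$
So $D'=\End(A_0)\otimes\QQ$ is a quaternion algebra with centre $F$, split at every finite place prime to $p$. It is also split at $p$, because $D'\otimes\QQ_p$ contains $E\otimes\QQ_p$, which has zero divisors.

Suppose that $D'$ is a division algebra. It has a positive involution, so by Albert's classification \cite[\S 21]{Mum70} it is ramified either at all real places of $F$ or at none. It would then be ramified at exactly three places or at no place, and both are impossible.
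\end{proof}

The following lemma is the reason for our choice of complex structure.

\begin{lem}\label{determinant}
The determinant of $\varphi$ on $V_\ell(A_x)$ over $E\otimes\QQ_\ell$ is an element $\alpha\in E$ which does not depend on $\ell\neq p$, and $\alpha/q$ is a root of unity.
\end{lem}

\begin{proof}
The subalgebra $E[\varphi]$ of $\End(A_x)\otimes\QQ$ is a product of number fields. Each of its elements has the same characteristic polynomial, with rational coefficients, on all the $V_\ell(A_x)$ and on the rational Dieudonn\'e module of $A_x$ \cite[Chap.~V]{Dem72}. All these modules are therefore obtained by extension of scalars from a single $E[\varphi]$-module $N$ of dimension $12$ over $\QQ$. The first assertion follows, with $\alpha=\det_E(\varphi\,|\,N)$.

Every complex conjugate of $\alpha$ is a product of two eigenvalues of $\varphi$. So $\alpha$ is an algebraic integer, all of whose complex absolute values equal $q$. In particular $\alpha\bar\alpha=q^2$, and $\alpha$ is a unit away from $p$.

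Let $\fP$ be one of the two primes of $E$ above $p$, and normalize valuations by $v(p)=1$. On the Dieudonn\'e module of the corresponding factor of $A_x[p^\infty]$, the determinant of $\varphi$ is $\mathrm N_{E_\fP/\QQ_p}(\alpha)$, which has valuation $3v_\fP(\alpha)$. This factor has dimension $3$, so $\varphi$ induces on it an isogeny of degree $q^3$. Hence $3v_\fP(\alpha)=3v(q)$. Thus $\alpha/q$ has absolute value $1$ at every place of $E$, and Kronecker's theorem applies.
\end{proof}

Let $\widehat\cC$ be the $p$-adic completion of $\cC$, and let $C$ be its rigid generic fibre. By GAGA, $\pi_1(C)$ is the profinite completion $\widehat\Delta$. This group acts on the Tate modules of the generic fibre of any formal abelian scheme over $\widehat\cC$.

\begin{prop}\label{half}
There is a formal abelian scheme $\fB\to\widehat\cC$ of relative dimension $3$ such that, for every prime $\ell$,
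$$V_\ell(\fB)\otimes\Qlb\simeq V_1\oplus V_2\oplus V_3$$
as representations of $\widehat\Delta$.
\end{prop}

\begin{proof}
Put $R=\End(A_0)$, which is an order in $\mathrm M_2(F)$, and $R_p=R\otimes\ZZ_p$. The idempotent $\varepsilon\in R_p$ is different from $0$ and $1$, so it is conjugate to $\mathrm{diag}(1,0)$ under $\GL_2(F_p)$. Since $\GL_2(F)$ is dense in $\GL_2(F_p)$, there is an idempotent $e\in\mathrm M_2(F)$ of rank one with $e\in\varepsilon+pR_p$. The element
$$u=e\varepsilon+(1-e)(1-\varepsilon)\in 1+pR_p$$
is a unit of $R_p$ and satisfies $u\varepsilon=eu$. It gives an isomorphism $\cG_0\simeq eA_0[p^\infty]$ of $p$-divisible groups over $C_0$.

Choose an integer $m$ prime to $p$ with $me\in R$. Over the function field of $C_0$, the image of $me$ is an abelian threefold. It has good reduction everywhere by the criterion of N\'eron--Ogg--Shafarevich, so it extends to an abelian scheme $B_0\to C_0$. The N\'eron property gives homomorphisms $a:A_0\to B_0$ and $b:B_0\to A_0$ with $ba=me$ and $ab=m$. It follows that
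$$B_0[p^\infty]\simeq eA_0[p^\infty]\simeq\cG_0 .$$

By the Serre--Tate theorem \cite[Theorem 1.2.1]{Kat81}, lifting an abelian scheme along a nilpotent thickening on which $p$ is nilpotent is equivalent to lifting its $p$-divisible group. This is an equivalence of categories, so it also applies over non-affine bases, by gluing. We apply it to the restrictions of $\cG$ to the schemes $\cC\otimes\cO_K/p^n$. The result is a formal abelian scheme $\fB\to\widehat\cC$ with special fibre $B_0$, whose $p$-divisible group is the completion of $\cG$.

For $\ell\neq p$, the $\ell$-power torsion of $\fB$ is \'etale, so $V_\ell(\fB)=V_\ell(B_0)=eV_\ell(A_0)$. As $e$ is conjugate to $1-e$, the sum of two copies of this representation is $H\otimes\QQ_\ell$. For $\ell=p$, we have $V_p(\fB)=(H\otimes\QQ_p)\varepsilon\simeq F_p^2$, with the standard action of $S(\QQ_p)=\SL_2(F_p)$. In both cases we obtain $V_1\oplus V_2\oplus V_3$ after extension of scalars.
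\end{proof}

\begin{rem}
An order of $F$ acts on $\fB$, and the three embeddings of $F$ occur in its Lie algebra with multiplicities $1$, $2$ and $0$. For an abelian threefold in characteristic $0$ they would be $1$, $1$ and $1$. So no fibre of $\fB$ over a classical point of $C$ is algebraic. A similar asymmetry, for the action of a cyclic group, underlies the examples of \cite{Pet21}.
\end{rem}

\subsection{The fundamental group of the total space}

Our example is the fibre product
$$\fX=\fB\times_{\widehat\cC}\widehat\cM ,$$
where $\widehat\cM$ is the $p$-adic completion of $\cM$. It is a formal abelian scheme of relative dimension $7$ over $\widehat\cC$, so it is smooth and proper of relative dimension $8$ over $\cO_K$. Its special fibre $X_0$ is an abelian scheme over a smooth projective curve, and is therefore projective \cite[XI.1.4]{Ray70}.

Let $f:X\to C$ be the generic fibre, and let $T=\prod_\ell T_\ell$ be the Tate module of a geometric fibre of $f$. By Propositions \ref{shimura} and \ref{half}, for every $\ell$ the representation of $\widehat\Delta$ on $T_\ell\otimes\Qlb$ has the form \eqref{forbidden}, with Zariski dense image in $\SL_2^3$.

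\begin{prop}\label{pione}
There is an isomorphism $\pi_1(X)\simeq T\rtimes\widehat\Delta$. Likewise $\pi_1(X_0)\simeq T'\rtimes\pi_1(C_0)$, where $T'$ is an abelian profinite group whose $\ell$-primary part is $T_\ell$ for every $\ell\neq p$.
\end{prop}

\begin{proof}
We work over $\CC_p$, fix a point $c\in C(\CC_p)$, and follow the argument of \cite[X.1]{SGA1}. Let $X'\to X$ be a connected finite \'etale Galois cover with group $\Phi$. Let $X'\to C'\to C$ be the Stein factorization \cite[9.6.3]{BGR84}. The curve $C'$ is normal, hence smooth. Since $X'\to C$ is smooth and $X'\to C'$ is surjective, the differential of $C'\to C$ vanishes nowhere. So $C'\to C$ is finite \'etale. It is Galois, since $\Phi$ acts on $C'$ with quotient $C$.

The fibres of $X'\to C'$ are connected, so the cover $X'\to X\times_CC'$ remains connected over the fibre $X_c$. Its Galois group, which is the kernel of $\Phi\to\mathrm{Gal}(C'/C)$, is thus the image of $\pi_1(X_c)$ in $\Phi$. Passing to the limit over $X'$, we obtain an exact sequence
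$$\pi_1(X_c)\To\pi_1(X)\To\pi_1(C)\To 1 ,$$
which is split by the zero section.

The fibre $X_c$ is an abeloid variety. Its fundamental group is its Tate module $T$, the multiplication maps being cofinal among its connected finite \'etale covers \cite[Appendix A]{BCHH}. These covers extend to the finite \'etale covers $[n]:X\to X$, so $\pi_1(X_c)\to\pi_1(X)$ is injective. On the fibre $X_c[n]$ of $[n]$ over the origin, $\pi_1(X_c)$ acts by translations, and $\pi_1(C)$ acts through the zero section by monodromy. This identifies the action in the semidirect product.

For $X_0$, the exact sequence and the fundamental group of the fibre are given by \cite[X.1.4 and XI.2.1]{SGA1}. The last paragraph then applies with $n$ prime to $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a prime $\ell$. Let $\Pi_\ell\subset T\rtimes\widehat\Delta$ be the kernel of the action on $T_\ell/\ell T_\ell$. Let $U\subset\Pi_\ell$ be an open subgroup, and let $\overline U$ be its image in $\widehat\Delta$. Denote by $P$ and $Q$ the pro-$\ell$ completions of $U$ and $\overline U$.

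The group $\overline U$ is the fundamental group of a finite \'etale cover of $C$, so $Q$ is a pro-$\ell$ surface group of genus at least $2$. Moreover $\overline U$ acts on $T_\ell$ through a pro-$\ell$ group, hence through $Q$. Pro-$\ell$ completion is right exact, and the pro-$\ell$ completion of $U\cap T$ is $U\cap T_\ell$. We get an exact sequence
$$U\cap T_\ell\To P\To Q\To 1 .$$
The first map is injective. Indeed, the natural homomorphism from $U$ to the pro-$\ell$ group $T_\ell\rtimes Q$ factors through $P$ and is injective on $U\cap T_\ell$.

The subgroup $U\cap T_\ell$ is open in $T_\ell$, and the image of $Q$ is still Zariski dense in the connected group $\SL_2^3$. Theorem \ref{criterion} therefore shows that $P$ is not the pro-$\ell$ completion of a K\"ahler group. This proves (ii).

Suppose now that an open subgroup $U'\subset\pi_1(X)$ is the profinite completion of a K\"ahler group $\Gamma$. Then $U'\cap\Pi_\ell$ is the profinite completion of a subgroup of finite index in $\Gamma$. This subgroup is again K\"ahler, and it has the same pro-$\ell$ completion as $U'\cap\Pi_\ell$. This contradicts (ii), and (i) follows.

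The same argument applies to $\pi_1(X_0)$ when $\ell\neq p$. Indeed, the pro-$\ell$ fundamental group of a smooth projective curve over $\overline{\mathbb F}_p$ is a pro-$\ell$ surface group of the same genus \cite[X.3]{SGA1}.
\end{proof}

The variety $X_0$ lifts formally to characteristic $0$ by construction. Its fundamental group nevertheless excludes algebraic liftings in a strong sense.

\begin{cor}\label{lifting}
Let $Y_0$ be a smooth proper connected variety over an algebraically closed field of characteristic $p$. Assume that $\pi_1(Y_0)$ and $\pi_1(X_0)$ have isomorphic open subgroups. Then $Y_0$ is not the special fibre of a smooth proper scheme over a discrete valuation ring of characteristic $0$. This applies in particular to every smooth proper variety birational to a finite \'etale cover of $X_0$.
\end{cor}

\begin{proof}
Fix $\ell\neq p$. Some finite \'etale cover $Y_0'$ of $Y_0$ has a fundamental group isomorphic to an open subgroup of $\Pi_\ell\subset\pi_1(X_0)$. If $Y_0$ lifts, then so does $Y_0'$, after completing the valuation ring. The pro-$\ell$ completion of $\pi_1(Y_0')$ is then that of the fundamental group of the geometric generic fibre \cite[X.3]{SGA1}, hence that of a smooth proper complex variety. Such a variety is birational to a projective manifold, so its fundamental group is K\"ahler. This contradicts Theorem \ref{main}(ii).
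\end{proof}

\begin{rem}
The obstruction depends on the multiplicities in \eqref{forbidden}, and not only on the local systems which occur. The abelian scheme $B_0\times_{C_0}B_0$ is isogenous to $A_0$. Together with Proposition \ref{half} for $\ell=p$, this shows that the Tate module of $\fB\times_{\widehat\cC}\fB$ is the completion of a $\Delta$-stable lattice in $H$. The generic fibre of $\fB\times_{\widehat\cC}\fX$ therefore has the fundamental group of a complex projective variety, although it retracts onto $X$. Similarly, $X_0$ is dominated by the reduction of $\cA\times_\cC\cM$. In this respect it differs from the varieties of \cite{vDdB21}, which are dominated by no liftable variety.
\end{rem}

\begin{qt}
What is the smallest dimension in which Theorem \ref{main}(i) can hold? The generic fibre of $\fB$, which has dimension $4$, is a natural candidate. The method of Theorem \ref{criterion} does not apply to it, since $V_1\oplus V_2\oplus V_3$ alone does occur over $\CC$, on complete curves in Hilbert modular threefolds.
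\end{qt}

\end{document}
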